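\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cS}{{\mathcal S}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theorem}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Binomial Thue Inequalities with at Most One Solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $n\ge 37$ and all positive integers $a,b$, the
inequality $0<|ax^n-by^n|\le e^{n/30}$ has at most one solution in positive
integers. This settles the cases left open by Bennett, Pink and R\'abai in
their study of $|ax^n-by^n|\le 3$, and extends Bennett's theorem on
$|ax^n-by^n|=1$ to the inequality $0<|ax^n-by^n|\le 2$ for all $n\ge3$. It
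also reduces the known bounds for the exponent in a binomial Thue equation by
a factor of about one hundred. The proof rests on an interpolation determinant
with multiplicities and on a variant of Dyson's lemma that remains sharp at
small heights.
\end{abstract}
\maketitle

\section{Introduction}

One of the best known results of explicit Diophantine approximation is
Bennett's theorem \cite{Be}: if $a,b$ are positive integers and $n\ge3$, then
$|ax^n-by^n|=1$ has at most one solution in positive integers. Its proof
combines four tools. Linear forms in two logarithms bound $n$ by a few hundred.
The hypergeometric method, supported by long computations, handles most of the
exponents that remain. Thue equations of small degree are solved one by one.
Finally, the equation $|x^n-2y^n|=1$ is covered by a theorem of Darmon and
Merel \cite{DM}, proved by the modular method.

It is natural to ask how far the right-hand side can be increased. Bennett,
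Pink and R\'abai \cite{BPR} considered
\begin{equation}\label{eqn:three}
0<|ax^n-by^n|\le 3,
\end{equation}
and proved uniqueness outside an explicit finite set of triples $(a,b,n)$.
Apart from three cubic forms, which really have two solutions, their exceptions
are the inequalities
\begin{equation}\label{eqn:open}
|x^n-3y^n|\le 3,\qquad |2x^n-5y^n|\le 3
\qquad(\text{$n$ prime, $37\le n\le 347$}).
\end{equation}
These fall between the available methods. The exponents are too small for
linear forms in logarithms, and too large for a direct resolution. The ratios
$3$ and $5/2$ are uncomfortably far from $1$ for the hypergeometric method.
Moreover, the solution $x=y=1$ obstructs the usual local and modular sieves.

The aims of this paper are:
\begin{enumerate}
\item[(I)] to prove an approximation estimate which is useful for exponents as
small as $37$, and for solutions of every size;
\item[(II)] to deduce a uniqueness theorem that covers (\ref{eqn:open}), with
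no condition on the coefficients.
\end{enumerate}
The estimate in (I) needs some notation, and is stated as
Theorem~\ref{thm:estimate}. Our Diophantine results are the following.

\begin{thm}\label{thm:three}
Let $a\le b$ be positive integers and let $n\ge3$. Then {\rm(\ref{eqn:three})}
has at most one solution in positive integers $x,y$, unless
\[
(a,b,n)=(1,2,3),\quad (1,3,3)\quad\text{or}\quad (2,5,3).
\]
In these cases the solutions are $(1,1)$ and, respectively, $(5,4)$, $(3,2)$,
$(19,14)$. In particular, the inequality $0<|ax^n-by^n|\le2$ never has more
than one solution in positive integers.
\end{thm}

For $n\le36$ this is the theorem of \cite{BPR}. Our contribution is the range
$n\ge37$, where much more is true.

\begin{thm}\label{thm:main}
Let $a,b$ be positive integers and let $n\ge37$. The inequality
\begin{equation}\label{eqn:main}
0<|ax^n-by^n|\le e^{n/30}
\end{equation}
has at most one solution in positive integers $x,y$.
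\end{thm}

\begin{thm}\label{thm:exponent}
Let $a,b,x,y,n$ be positive integers with $xy>1$, and suppose that
$ax^n-by^n=c\neq0$. Then
\[
n<\max\bigl\{37,\ 30\log\max\{a,b,|c|\}\bigr\}.
\]
\end{thm}

Theorem~\ref{thm:main} is of the right shape: we cannot replace $e^{n/30}$ by
$2^n$, as the form $x^n-y^n$ and the pairs $(2,1)$, $(1,2)$ show.

The proof of Theorem~\ref{thm:main} proceeds as follows.
\begin{enumerate}
\item[(i)] Two solutions give two radicals $\theta_i=(a/b)^{1/n}x_i/y_i$ close
to $1$. A gap principle shows that one of them is much closer than the other.
\item[(ii)] We form a matrix from the derivatives of the monomials
$X^{s_1}Y^{s_2}$, with $n\mid s_1+s_2$, at the points $(1,1)$ and
$(\theta_1,\theta_2)$. Its entries are rational.
\item[(iii)] We prove a zero lemma, which shows that this matrix has a non-zero
minor $\Delta$ using all but a proportion $1/n$ of its columns.
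\item[(iv)] We bound $|\Delta|$ from above by expanding its columns in Hermite
polynomials, and from below by clearing denominators.
\item[(v)] We let the size of the matrix tend to infinity. What remains is a
linear inequality, which contradicts (i).
\end{enumerate}

We add some comments on the origin of these ideas. The use of one good
approximation to exclude another is the Thue--Siegel principle. It was made
effective, by means of Dyson's lemma \cite{Dy}, by Bombieri \cite{Bo82}, and
applied to radicals by Bombieri and Mueller \cite{BM}. The restriction to
monomials invariant under the $n$-th roots of unity is Bombieri's equivariant
method \cite{Bo93}. Interpolation determinants are due to Laurent (see
\cite{La}), and were brought into this setting by Corvaja \cite{Co} and by
Bombieri and Cohen \cite{BC}. What we add is the form of the zero lemma in
(iii) and the estimate in (iv). The first removes any need to search for small
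solutions, and the second keeps the constants small.

Section~\ref{sec:survey} reviews earlier work, and Section~\ref{sec:prelim}
contains two elementary lemmas. In Section~\ref{sec:reduce} we deduce
Theorems~\ref{thm:three} and~\ref{thm:exponent} from Theorem~\ref{thm:main}.
The zero lemma is proved in Section~\ref{sec:zero}, the approximation estimate
in Section~\ref{sec:estimate}, and Theorem~\ref{thm:main} in
Section~\ref{sec:proof}. The proofs of Theorems~\ref{thm:main}
and~\ref{thm:exponent} involve no machine computation.

\section{A Short Survey of Earlier Results}\label{sec:survey}

The literature on binomial Thue equations is large, and we mention only the
results closest to ours. Solutions are understood to be in positive integers.

\begin{itemize}
\item Siegel \cite{Si} proved that $|ax^n-by^n|\le c$ has at most one coprime
solution when $ab$ is large in terms of $c$ and $n$. His method was refined by
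Domar \cite{Do} and Evertse \cite{Ev}. These uniqueness criteria do not apply
to forms with small coefficients, such as those in (\ref{eqn:open}).
\item Mignotte \cite{Mi} bounded the exponent in $ax^n-by^n=c$, using the
estimates of Laurent, Mignotte and Nesterenko \cite{LMN}. For $b=c=1$ his bound
is about $10^4\log a$. Pint\'er \cite{Pi} lowered the constant to about $3100$.
Theorem~\ref{thm:exponent} has $30$ in its place.
\item Bennett and de Weger \cite{BW} proved uniqueness for $|ax^n-by^n|=1$
outside a finite set of triples, all with $17\le n\le347$. Bennett \cite{Be}
removed these exceptions. For $n\ge37$, Theorem~\ref{thm:main} contains both
results.
\item Calegari, Dimitrov and Tang \cite{CDT} obtained effective irrationality
measures for roots of high order from their arithmetic holonomy bounds.
\item Very recently, Lombardo \cite{Lo} used interpolation determinants to solve
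$x^2-D=y^p$ for $D=2,3,5$. As in (\ref{eqn:open}), the difficulty there is a
solution that exists for every exponent. We make no use of his results.
\end{itemize}

The only Diophantine theorem that we need to quote is the following.

\begin{theorem}[Bennett, Pink and R\'abai \cite{BPR}]\label{thm:BPR}
Let $a<b$ be positive integers, let $n\ge3$, and suppose that
{\rm(\ref{eqn:three})} has more than one solution. Then either $(a,b,n)$ is one
of the three triples in Theorem~\ref{thm:three}, and the solutions are those
listed there, or $(a,b)\in\{(1,3),(2,5)\}$ and $n$ is a prime with
$37\le n\le347$.
\end{theorem}

\section{Preliminaries}\label{sec:prelim}

Fix positive integers $a,b,n$. To a pair $(x,y)$ of positive integers we attach
\[
A=ax^n,\qquad B=by^n,\qquad \theta=(A/B)^{1/n},\qquad \delta=|\log\theta|,
\]
and
\[
H=\frac{\log(AB)}{n}=\log(xy)+\frac{\log(ab)}{n}.
\]
The quantities attached to a pair $(x_i,y_i)$ carry the subscript $i$.

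\begin{lem}\label{lem:one}
If $(x,y)$ satisfies {\rm(\ref{eqn:main})}, then $x,y$ are coprime, $\delta>0$,
and
\[
H\le\frac1{15}+\frac2n\Bigl(\log\frac1\delta-\log n\Bigr).
\]
\end{lem}
\begin{proof}
The non-zero integer $A-B$ is divisible by $\gcd(x,y)^n$, and $|A-B|<2^n$.
This gives the first two assertions. The third follows from
\[
e^{n/30}\ge|A-B|=2\sqrt{AB}\,\sinh(n\delta/2)\ge n\delta\, e^{nH/2}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:gap}
Let $(x_1,y_1)$, $(x_2,y_2)$ be distinct pairs of coprime positive integers, and
put $m=\min\{x_1y_2,x_2y_1\}$. Then
\[
\delta_1+\delta_2\ge\log(1+1/m),\qquad x_1y_1x_2y_2\ge m(m+1).
\]
If moreover $\delta_1+\delta_2\le1/15$, then
\[
\tfrac12(H_1+H_2)\ge-\log(\delta_1+\delta_2)-0.001 .
\]
\end{lem}
\begin{proof}
We have $\theta_1/\theta_2=x_1y_2/(x_2y_1)\neq1$, which gives the first two
inequalities. Since $\log(1+1/m)\ge2/(2m+1)$, the extra hypothesis yields
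$2m+1\ge2/(\delta_1+\delta_2)\ge30$. Hence
\[
e^{H_1+H_2}\ge m(m+1)=\frac{(2m+1)^2-1}{4}
\ge\frac{1-1/900}{(\delta_1+\delta_2)^2}.\qedhere
\]
\end{proof}

\section{Reduction to Theorem~\ref{thm:main}}\label{sec:reduce}

In this section we assume Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
If $a=b$, then (\ref{eqn:three}) has no solution. Let $a<b$. For $n\le36$ we
apply Theorem~\ref{thm:BPR}. For $n\ge37$ we have $e^{n/30}>3$, and we apply
Theorem~\ref{thm:main}. In each of the three exceptional cases one of the two
solutions has $|ax^3-by^3|=3$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
Suppose that $n\ge37$ and $\max\{a,b,|c|\}\le e^{n/30}$. If $a=b$, then
$|c|\ge2^n-1$, which is impossible. If $a\ne b$, then $(1,1)$ and $(x,y)$ are
distinct solutions of (\ref{eqn:main}), contrary to Theorem~\ref{thm:main}.
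\end{proof}

\section{A Zero Lemma}\label{sec:zero}

Let $n\ge2$, and let $U_1,U_2$ be real numbers with $U_2\ge nU_1>0$. For a
non-zero $F\in\bC[X,Y]$ and a point $P=(x_P,y_P)\in\bC^2$, put
\[
w_P(F)=\min\bigl\{t_1U_1+t_2U_2:\
\partial_X^{t_1}\partial_Y^{t_2}F(P)\neq0\bigr\}.
\]
Then $w_P(FG)=w_P(F)+w_P(G)$. If $F,G$ are coprime, their intersection
multiplicity at $P$ satisfies
\begin{equation}\label{eqn:local}
i_P(F,G)\ge\frac{w_P(F)\,w_P(G)}{U_1U_2}.
\end{equation}
Indeed, by continuity and homogeneity it is enough to check this when $U_1,U_2$
are integers. The substitution $X=x_P+u^{U_1}$, $Y=y_P+v^{U_2}$ then multiplies
the intersection multiplicity by $U_1U_2$, and produces curves with
multiplicities $w_P(F)$ and $w_P(G)$ at the origin.

Let $\cS\subset\bC^2$ be a set of $2n$ points whose first coordinates are
distinct and whose second coordinates are distinct.

\begin{lem}\label{lem:self}
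Let $Q\in\bC[X,Y]$ be irreducible, with $d_1=\deg_XQ\ge1$ and
$d_2=\deg_YQ\ge1$. Then
\[
2d_1d_2\ge\Bigl(1-\frac1n\Bigr)\sum_{P\in\cS}\frac{w_P(Q)^2}{U_1U_2}.
\]
\end{lem}
\begin{proof}
Regard $Q$ as a form of bidegree $(d_1,d_2)$ on $\bP^1\times\bP^1$, with
$X=X_1/X_0$. The form $Q'=\partial Q/\partial X_1$ has bidegree $(d_1-1,d_2)$
and is coprime to $Q$. So $Q$ and $Q'$ meet $2d_1d_2-d_2$ times. Euler's
relation gives $X_1Q'\in(Q,X_0)$, whence $i_P(Q,Q')\ge i_P(Q,X_0)$ at every
point $P$ of the line $X_0=0$. This line therefore accounts for at least $d_2$
of the intersections, and
\[
\sum_{P\in\cS}i_P(Q,\partial_XQ)\le2d_1d_2-2d_2\le2d_1d_2-2.
\]
As $\cS$ has $2n$ elements, it is enough to prove, for each $P\in\cS$, that
\begin{equation}\label{eqn:point}
i_P(Q,\partial_XQ)+\frac1n\ge\Bigl(1-\frac1n\Bigr)\frac{w^2}{U_1U_2},
\qquad\text{where } w=w_P(Q).
\end{equation}

This is clear if $w=0$. If $w\ge U_2$, then
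$w_P(\partial_XQ)\ge w-U_1\ge(1-1/n)w$, and (\ref{eqn:point}) follows from
(\ref{eqn:local}).

Suppose finally that $0<w<U_2$. Then $w=jU_1$, where $j\ge1$ is the order of
$Q(X,y_P)$ at $x_P$. Both $Q$ and $\partial_XQ$ lie in the ideal
$\bigl((X-x_P)^{j-1},Y-y_P\bigr)$, so $i_P(Q,\partial_XQ)\ge j-1$. On the other
hand,
\[
\frac{w^2}{U_1U_2}\le\min\{j,\ j^2/n\}.
\]
If $j\ge n$, we conclude from $(1-1/n)j\le j-1$. If $1\le j\le n$, we conclude
from $(1-1/n)j^2/n\le j-1+1/n$. The last inequality holds for $j=1$ and $j=n$,
and hence in between by convexity.
\end{proof}

\begin{prop}\label{prop:zero}
Let $M_1,M_2,Z$ be positive real numbers such that the numbers
$\eta_i=Z/(M_iU_i)$ satisfy $\eta_1+\eta_2\le1$. Suppose that $F\in\bC[X,Y]$ is
non-zero, that $\deg_XF\le M_1$ and $\deg_YF\le M_2$, and that $w_P(F)>Z$ for
all $P\in\cS$. Then
\[
\eta_1\eta_2<\frac1{n-1}.
\]
\end{prop}
\begin{proof}
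Write $F=F_1(X)F_2(Y)G$, where $G=\prod Q_j^{e_j}$ and the $Q_j$ are pairwise
coprime irreducible polynomials involving both variables. Let $f_i=\deg F_i$,
and let $(d_{j1},d_{j2})$ be the bidegree of $Q_j$. For all $j,k$ we have
\[
U_1U_2\,(d_{j1}d_{k2}+d_{k1}d_{j2})\ge
\Bigl(1-\frac1n\Bigr)\sum_{P\in\cS}w_P(Q_j)\,w_P(Q_k).
\]
For $j\ne k$ this follows from B\'ezout's theorem and (\ref{eqn:local}), and
for $j=k$ it is Lemma~\ref{lem:self}. Multiplying by $e_je_k$ and summing gives
\begin{equation}\label{eqn:G}
2U_1U_2(M_1-f_1)(M_2-f_2)\ge\Bigl(1-\frac1n\Bigr)\sum_{P\in\cS}w_P(G)^2.
\end{equation}
Put $z_P=w_P(F_1F_2)$. By the hypothesis on the coordinates of the points of
$\cS$, we have $\sum_P z_P\le f_1U_1+f_2U_2$. Also
\[
w_P(G)^2\ge2Zw_P(G)-Z^2>Z^2-2Zz_P.
\]
Thus (\ref{eqn:G}) implies
\[
U_1U_2(M_1-f_1)(M_2-f_2)>(n-1)Z^2-Z(f_1U_1+f_2U_2).
\]
Divide by $M_1M_2U_1U_2$ and put $\xi_i=f_i/M_i\in[0,1]$. We obtain
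\[
(n-1)\eta_1\eta_2<(1-\xi_1)(1-\xi_2)+\eta_2\xi_1+\eta_1\xi_2 .
\]
The first term on the right is at most $1-\max\{\xi_1,\xi_2\}$, and the other
two add up to at most $\max\{\xi_1,\xi_2\}$.
\end{proof}

\begin{remark}
In this situation Dyson's lemma, in the form given in \cite{Bo82}, yields
$n\eta_1\eta_2\le1+(n-1)M_2/M_1$. Its error term is small only when the second
approximation has large height. For an earlier treatment of Dyson's lemma by
intersection theory, see Nakamaye \cite{Na}.
\end{remark}

\section{An Estimate for Two Approximations to a Radical}\label{sec:estimate}

\subsection{Preliminaries}
Let $\mathrm{He}_l$ be the monic Hermite polynomial of degree $l$ for the
weight $e^{-x^2/2}$, and put $h_l=\mathrm{He}_l/\sqrt{l!}$. Cram\'er's
inequality \cite[22.14.17]{AS} states that
\begin{equation}\label{eqn:cramer}
|h_l(x)|\le1.09\,e^{x^2/4}\qquad(l\ge0,\ x\text{ real}).
\end{equation}
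The next lemma is a computation with the Bargmann transform \cite{Ba}.

\begin{lem}\label{lem:hermite}
Let $t\ge0$ be an integer, and let $\sigma>0$, $\rho>1$ and $\lambda$ be real.
There is a polynomial $p(s)$, with leading term $s^t/t!$, such that for all
real $s$
\[
p(s)e^{\lambda s}=\sum_{l\ge0}c_l\,h_l(s/\sigma),\qquad
|c_l|\le\frac{(\sigma\rho)^t}{\sqrt{t!}}\,
\exp\Bigl(\frac{\lambda^2\sigma^2(1+\rho^2)}{2}\Bigr)\rho^{-l}.
\]
\end{lem}
\begin{proof}
For an entire function $g$ of exponential type, put
\[
(Tg)(x)=\frac1{\sqrt{2\pi}}\int_{-\infty}^{\infty}g(x+iv)\,e^{-v^2/2}\,dv.
\]
Then $T(z^l)=\mathrm{He}_l(x)$ and $T(e^{\tau z})=e^{\tau x-\tau^2/2}$.
Differentiating with respect to $\tau$ shows that $T(z^le^{\tau z})$ is
$e^{\tau x-\tau^2/2}$ times a monic polynomial of degree $l$. Take
$\tau=\lambda\sigma$ and
\[
g(z)=e^{\tau^2/2}(z-\tau\rho^2)^te^{\tau z}=\sum_{l\ge0}g_lz^l.
\]
Then $(Tg)(x)=q(x)e^{\tau x}$ with $q$ monic of degree $t$. Since $g$ has
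exponential type we may integrate term by term, and so
$q(x)e^{\tau x}=\sum g_l\sqrt{l!}\,h_l(x)$. Moreover, integrating with respect
to area,
\[
\begin{split}
\sum_{l\ge0}|g_l|^2\,l!\,\rho^{2l}
&=\frac1\pi\int_{\bC}|g(\rho z)|^2e^{-|z|^2}
=\frac{\rho^{2t}e^{\tau^2(1+\rho^2)}}{\pi}
\int_{\bC}|z-\tau\rho|^{2t}e^{-|z-\tau\rho|^2}\\
&=t!\,\rho^{2t}e^{\tau^2(1+\rho^2)}.
\end{split}
\]
The lemma follows with $p(s)=\sigma^tq(s/\sigma)/t!$.
\end{proof}

\begin{lem}\label{lem:lattice}
Let $\ell_1,\ell_2>0$. The sum of $l_1\ell_1+l_2\ell_2$ over any $D$ distinct
pairs $(l_1,l_2)$ of non-negative integers is at least
\[
\Theta=\tfrac23D\sqrt{2D\ell_1\ell_2}-\tfrac12D(\ell_1+\ell_2).
\]
\end{lem}
\begin{proof}
The unit squares having these pairs as lower left corners fill a region of area
$D$ in the positive quadrant. The integral of $u\ell_1+v\ell_2$ over this region
exceeds the sum in question by $D(\ell_1+\ell_2)/2$. Among all regions of area
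$D$ in the quadrant, the integral is least for the triangle
$u\ell_1+v\ell_2\le\sqrt{2D\ell_1\ell_2}$, where it equals
$\frac23D\sqrt{2D\ell_1\ell_2}$.
\end{proof}

For the rest of this section, $n\ge37$, and $(x_1,y_1)$, $(x_2,y_2)$ are pairs
of positive integers. With the notation of Section~\ref{sec:prelim}, we fix
real numbers $U_1,U_2$ such that
\begin{equation}\label{eqn:U}
0<\delta_i\le e^{-U_i}\quad(i=1,2),\qquad U_2\ge nU_1>0.
\end{equation}
We also fix $\eta_1,\eta_2>0$ such that
\begin{equation}\label{eqn:eta}
\eta_1+\eta_2\le1,\qquad\eta_1\eta_2=\frac1{n-1},\qquad
\ell_i:=U_i+\log(2\eta_i)\ge3\quad(i=1,2).
\end{equation}

\subsection{The determinant}
Let $Z>0$ be a parameter, which will tend to infinity. Implied constants may
depend on all the data fixed above, but not on $Z$. Put
\[
N_i=Z/U_i,\qquad M_i=N_i/\eta_i\qquad(i=1,2),
\]
and
\[
\begin{split}
\cR(Z)&=\{(s_1,s_2)\in\Z^2:\ |s_1|\le M_1/2,\ |s_2|\le M_2/2,\
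n\mid s_1+s_2\},\\
\cC(Z)&=\{(k,t_1,t_2):\ k\in\{0,1\},\ t_1,t_2\in\Z_{\ge0},\
t_1U_1+t_2U_2\le Z\}.
\end{split}
\]
We call $t_1U_1+t_2U_2$ the \emph{weight} of $(k,t_1,t_2)$. Consider the matrix
with rows indexed by $\cR(Z)$, columns indexed by $\cC(Z)$, and entries
\[
\binom{s_1}{t_1}\binom{s_2}{t_2}\bigl(\theta_1^{s_1}\theta_2^{s_2}\bigr)^k.
\]
The entries are rational, because $n\mid s_1+s_2$. Let $D$ be the number of
rows. The rows are the points of a fixed lattice of index $n$ lying in a
rectangle, so
\begin{equation}\label{eqn:D}
D=\frac{M_1M_2}{n}+O(Z+1)=\frac{n-1}{n}N_1N_2+O(Z+1),
\end{equation}
and, for large $Z$,
\begin{equation}\label{eqn:moments}
\frac1D\sum_{\cR(Z)}|s_i|=\frac{M_i}{4}+O(1),\qquad
\frac1D\sum_{\cR(Z)}s_i^2=\frac{M_i^2}{12}+O(Z).
\end{equation}

\begin{lem}\label{lem:rank}
For every $Z>0$, the rows of this matrix are linearly independent.
\end{lem}
\begin{proof}
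A relation between the rows gives a non-zero Laurent polynomial
$F=\sum_{\cR(Z)}c_{s_1,s_2}X^{s_1}Y^{s_2}$ such that
$\partial_X^{t_1}\partial_Y^{t_2}F$ vanishes at $(1,1)$ and at
$(\theta_1,\theta_2)$ whenever $t_1U_1+t_2U_2\le Z$. Since
$F(\zeta X,\zeta Y)=F(X,Y)$ for $\zeta^n=1$, the same is true at all points of
\[
\cS=\{(\zeta\theta_1^k,\zeta\theta_2^k):\ \zeta^n=1,\ k=0,1\}.
\]
Each $\theta_i$ is positive and different from $1$, so $\cS$ is as in
Section~\ref{sec:zero}. After multiplication by a monomial, $F$ satisfies the
hypotheses of Proposition~\ref{prop:zero}. This contradicts
$\eta_1\eta_2=1/(n-1)$.
\end{proof}

Order the columns by increasing weight, breaking ties in any way, and select
each column that is not a linear combination of its predecessors. By
Lemma~\ref{lem:rank} we select exactly $D$ columns. Let $\Delta\neq0$ be their
determinant.

\begin{lem}\label{lem:weights}
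The weights of the selected columns add up to at most $\frac23DZ+O(Z^2)$.
\end{lem}
\begin{proof}
Let $0<z\le Z$. As $\cR(z)\subseteq\cR(Z)$, Lemma~\ref{lem:rank} shows that the
columns of weight at most $z$ have rank at least $|\cR(z)|$. Hence at most
$D-|\cR(z)|$ selected columns have weight greater than $z$. By (\ref{eqn:D}),
the sum of the weights is at most
\[
\int_0^Z\bigl(D-|\cR(z)|\bigr)\,dz
=\int_0^ZD\Bigl(1-\frac{z^2}{Z^2}\Bigr)dz+O(Z^2).\qedhere
\]
\end{proof}

\subsection{An upper bound for $|\Delta|$}

\begin{prop}\label{prop:upper}
As $Z\to\infty$,
\[
\frac{\log|\Delta|}{D}\le\frac{2Z}{3}+1.256\,\frac{N_1+N_2}{3}
-\frac23\sqrt{2D\ell_1\ell_2}+O(\log Z).
\]
\end{prop}
\begin{proof}
We first make two changes which do not affect $\Delta$. We multiply the row
$(s_1,s_2)$ by $(\theta_1^{s_1}\theta_2^{s_2})^{-1/2}$. The product of these
factors is $1$, since $\cR(Z)$ is symmetric about the origin. Next, in each
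selected column $(k,t_1,t_2)$, we replace $\binom{s_1}{t_1}\binom{s_2}{t_2}$ by
$p_1(s_1)p_2(s_2)$, where $p_i$ is any polynomial with leading term
$s^{t_i}/t_i!$. This adds to the column a combination of columns of smaller
weight, and those lie in the span of the earlier selected columns. The column
now has entries
\[
p_1(s_1)e^{\lambda_1s_1}\cdot p_2(s_2)e^{\lambda_2s_2},\qquad
\lambda_i=(k-\tfrac12)\log\theta_i.
\]

We choose $p_i$ by Lemma~\ref{lem:hermite}, with
\[
\sigma_i=\frac{M_i}{3\sqrt{N_i}},\qquad\rho_i=e^{\ell_i}=2\eta_ie^{U_i}.
\]
Then $\sigma_i\rho_i=\frac23\sqrt{N_i}\,e^{U_i}$, and
$|\lambda_i|\sigma_i\rho_i\le\frac13\sqrt{N_i}$ by (\ref{eqn:U}). Using
$t!\ge(t/e)^t$ and $\rho_i\ge e^3$, we can write the entries of the column as
\begin{equation}\label{eqn:expand}
\sum_{l_1,l_2\ge0}c_{l_1,l_2}\,h_{l_1}(s_1/\sigma_1)\,h_{l_2}(s_2/\sigma_2),
\qquad|c_{l_1,l_2}|\le e^{W-l_1\ell_1-l_2\ell_2},
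\end{equation}
where
\[
W=\sum_{i=1}^2\Bigl(t_iU_i+\phi_i(t_i)+\frac{1+e^{-6}}{18}N_i\Bigr),\qquad
\phi_i(t)=\frac t2\log\frac{4eN_i}{9t},\quad\phi_i(0)=0.
\]

Expand $\Delta$ by multilinearity, using (\ref{eqn:expand}). A term vanishes
unless the $D$ pairs $(l_1,l_2)$ chosen in the different columns are distinct.
By (\ref{eqn:cramer}) and (\ref{eqn:moments}), each of the resulting
determinants of Hermite polynomials has absolute value at most
\[
D!\,(1.09)^{2D}\exp\sum_{\cR(Z)}
\Bigl(\frac{s_1^2}{4\sigma_1^2}+\frac{s_2^2}{4\sigma_2^2}\Bigr)
=\exp\Bigl(\frac3{16}D(N_1+N_2)+O(D\log Z)\Bigr).
\]
By Lemma~\ref{lem:lattice}, the sum of $\prod e^{-l_1\ell_1-l_2\ell_2}$ over
all $D$-tuples of distinct pairs is at most
\[
e^{-(1-1/Z)\Theta}
\Bigl(\sum_{l_1,l_2\ge0}e^{-(l_1\ell_1+l_2\ell_2)/Z}\Bigr)^D
=\exp\Bigl(-\frac23D\sqrt{2D\ell_1\ell_2}+O(D\log Z)\Bigr).
\]
Consequently, if $\overline W$ is the mean of $W$ over the selected columns,
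\begin{equation}\label{eqn:almost}
\frac{\log|\Delta|}{D}\le\overline W+\frac3{16}(N_1+N_2)
-\frac23\sqrt{2D\ell_1\ell_2}+O(\log Z).
\end{equation}

It remains to bound $\overline W$. The mean of $t_1U_1+t_2U_2$ is at most
$2Z/3+O(1)$, by Lemma~\ref{lem:weights}. Since $4e>9$, the function $\phi_i$ is
non-negative on $[0,N_i]$. Its sum over the selected columns is therefore at
most its sum over $\cC(Z)$, which up to $O(Z^2\log Z)$ is
\[
N_1N_2N_i\int_0^1u(1-u)\log\frac{4e}{9u}\,du=N_1N_2\,\frac{\kappa N_i}{3},
\qquad\kappa=\frac12\log\frac{4e}{9}+\frac5{12}<0.5113.
\]
By (\ref{eqn:D}), the total coefficient of $N_i/3$ in (\ref{eqn:almost}) is
thus at most
\[
\frac{n}{n-1}\,\kappa+\frac{1+e^{-6}}{6}+\frac9{16}
<0.5256+0.1671+0.5625<1.256.\qedhere
\]
\end{proof}

\subsection{A lower bound for $|\Delta|$}

\begin{prop}\label{prop:lower}
As $Z\to\infty$,
\[
\frac{\log|\Delta|}{D}\ge-\frac{M_1H_1+M_2H_2}{8}+O(1).
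\]
\end{prop}
\begin{proof}
Put $E_i=\frac12\sum_{\cR(Z)}|s_i|$. By symmetry, $E_i$ is an integer, and the
sum of $s_i$ over any subset of $\cR(Z)$ lies between $-E_i$ and $E_i$. Going
back to the original entries, we see that $\Delta$ is a linear combination,
with integer coefficients, of numbers $\theta_1^{e_1}\theta_2^{e_2}$ with
$e_i\in\Z$ and $|e_i|\le E_i$. Now
\[
\theta_i^{e_i}(A_iB_i)^{E_i/n}=A_i^{(E_i+e_i)/n}B_i^{(E_i-e_i)/n}
\]
is an algebraic integer. Hence $\Delta\,(A_1B_1)^{E_1/n}(A_2B_2)^{E_2/n}$ is a
non-zero algebraic integer. Its $n$-th power is rational, so its absolute value
is at least $1$. Thus $\log|\Delta|\ge-E_1H_1-E_2H_2$, and we conclude by
(\ref{eqn:moments}).
\end{proof}

\subsection{Synthesis}
We compare Propositions~\ref{prop:upper} and~\ref{prop:lower}, divide by $Z/3$,
and let $Z$ tend to infinity. In view of (\ref{eqn:D}), this proves the
following.

\begin{theorem}\label{thm:estimate}
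Let $a,b,x_1,y_1,x_2,y_2$ be positive integers and let $n\ge37$. If the real
numbers $U_1,U_2,\eta_1,\eta_2>0$ satisfy {\rm(\ref{eqn:U})} and
{\rm(\ref{eqn:eta})}, then
\[
\sqrt{\frac{8(n-1)}{n}\cdot\frac{\ell_1\ell_2}{U_1U_2}}\le
2+\sum_{i=1}^2\frac1{U_i}\Bigl(1.256+\frac{3H_i}{8\eta_i}\Bigr).
\]
\end{theorem}

We shall need only one choice of $\eta_1,\eta_2$.

\begin{cor}\label{cor:linear}
Let $n\ge37$. Suppose that {\rm(\ref{eqn:U})} holds, that $U_1\ge3$, and that
\begin{equation}\label{eqn:H2}
H_2\le\frac1{15}+\frac2n(U_2-\log n).
\end{equation}
Then $U_1<3.17+1.78\,H_1$.
\end{cor}
\begin{proof}
Take $\eta_1=3/5$ and $\eta_2=5/(3(n-1))$, and put $r=(n-1)/n$. The function
$n^{-1}\log(0.3(n-1))$ decreases for $n\ge37$, and is less than $0.0644$ at
$n=37$. As $n\le U_2/U_1$, we get
\[
\ell_1\ge U_1+0.1823,\qquad
\ell_2\ge U_2-0.0644\,n\ge\frac{U_2}{U_1}(U_1-0.0644).
\]
In particular (\ref{eqn:eta}) holds. Since $U_1\ge3$, we have
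\[
(U_1+0.1823)(U_1-0.0644)\ge(U_1+0.056)^2.
\]
So the left-hand side in Theorem~\ref{thm:estimate} is at least
$\sqrt{8r}\,(U_1+0.056)/U_1$.

Next, (\ref{eqn:H2}) and the inequality $0.45\,r\log n>1.256$ give
\[
1.256+\frac{3H_2}{8\eta_2}\le1.256+0.45\,r\Bigl(U_2+\frac n{30}-\log n\Bigr)
\le U_2\Bigl(0.45\,r+\frac{0.015}{U_1}\Bigr).
\]
Multiplying the inequality of Theorem~\ref{thm:estimate} by $U_1$, we find that
\[
\bigl(\sqrt{8r}-2-0.45\,r\bigr)U_1\le1.271-0.056\sqrt{8r}+0.625\,H_1.
\]
For $36/37\le r\le1$ the coefficient of $U_1$ increases with $r$, and the
right-hand side decreases. At $r=36/37$ we have $\sqrt{8r}>2.7899$ and
$0.45\,r<0.4379$. Hence $0.352\,U_1<1.115+0.625\,H_1$, and the corollary
follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose that $n\ge37$ and that (\ref{eqn:main}) has two distinct solutions
$(x_1,y_1)$ and $(x_2,y_2)$, numbered so that $\delta_1\ge\delta_2$. By
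Lemma~\ref{lem:one}, both pairs are coprime and $\delta_2>0$. Put
\[
V_i=-\log\delta_i\quad(i=1,2),\qquad U_2=V_2.
\]
Lemma~\ref{lem:one} also gives (\ref{eqn:H2}). To contradict
Corollary~\ref{cor:linear}, it is therefore enough to find $U_1$ with
\begin{equation}\label{eqn:goal}
3.17+1.78\,H_1\le U_1\le\min\{V_1,\ V_2/n\}.
\end{equation}

\medskip
\noindent{\it The case $\delta_1\le1/30$}
\smallskip

Since $\log30>3.4$, we may write $V_1=3.4+d$ with $d>0$. Note that
$V_1-\log n<d$. Lemmas~\ref{lem:one} and~\ref{lem:gap} give
\[
\frac1{15}+\frac{V_1+V_2-2\log n}{n}\ge\frac{H_1+H_2}{2}
\ge V_1-\log\bigl(1+e^{V_1-V_2}\bigr)-0.001,
\]
and so
\begin{equation}\label{eqn:V2}
\frac{V_2}{n}\ge3.332+0.9\,d-\log\bigl(1+e^{V_1-V_2}\bigr).
\end{equation}
The logarithm here is at most $\log2$. Hence $V_2\ge37(2.6+0.9\,d)>V_1+90$, and
the logarithm is in fact less than $0.002$. It now follows from (\ref{eqn:V2})
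that
\[
U_1=3.33+0.9\,d
\]
satisfies the second inequality in (\ref{eqn:goal}). By Lemma~\ref{lem:one} we
have $H_1\le1/15+2d/37$, so that
\[
3.17+1.78\,H_1<3.29+0.1\,d<U_1.
\]
This gives (\ref{eqn:goal}).

\medskip
\noindent{\it The case $\delta_1>1/30$}
\smallskip

Put $C=e^{n/30}>3$. If $A_1$ and $B_1$ were both at least $2$, we would have
$e^{n\delta_1}\le1+C/2<C$, contrary to our assumption. So one of them is $1$,
and the other is an integer $q$ with $2\le q\le C+1<2^n$. Therefore
\[
x_1=y_1=1,\qquad ab=q,\qquad H_1=\delta_1=\frac{\log q}{n}.
\]
We have $n\ge\max\{37,\,30\log(q-1)\}$. According as $q\le4$, $q=5$ or $q\ge6$,
this bounds $\delta_1$ by
\[
\frac{\log4}{37},\qquad\frac{\log5}{42}\qquad\text{or}\qquad
\frac{\log6}{30\log5}.
\]
In every case $H_1=\delta_1<1/26$, and $V_1>\log26>3.25$.

As $x_2y_2\ge2$, Lemma~\ref{lem:one} gives
$\delta_2\le2^{-n/2}e^{n/30}/n<10^{-6}$. Thus
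$\delta_1+\delta_2<\log(26/25)$. In Lemma~\ref{lem:gap} we must then have
$m\ge26$, and so $x_2y_2\ge26\cdot27=702$. Consequently
\[
H_2=\log(x_2y_2)+H_1>\log702+\frac1{30}>6.58.
\]
Using Lemma~\ref{lem:one} once more, we obtain
\[
\frac{V_2}{n}\ge\frac{H_2}{2}-\frac1{30}>3.25.
\]
Since $3.17+1.78/26<3.24$, the number $U_1=3.25$ satisfies (\ref{eqn:goal}).

We have reached a contradiction in both cases, and Theorem~\ref{thm:main} is
proved.\qed

\end{document}
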